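\documentclass{amsart}
\usepackage{amsmath,amscd,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{bigprop}[bigthm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_2}
\newcommand{\CP}{\mathbb CP}
\newcommand{\RP}{\mathbb RP}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Poincar\'e duality and Hopf invariant one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a $k$-connected Poincar\'e complex of dimension $2m$ with
odd intersection form exactly when the Radon--Hurwitz number $2^{\phi(k)}$
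divides $m$. The case $k=m-1$ is Adams's Hopf invariant one theorem. It follows
that a closed topological $n$-manifold of connectivity at least $2\log_2 n$ has
signature divisible by $8$. We also determine when $k$-connected Poincar\'e
complexes carry a natural Kervaire form, and we give an application to
Hodgson's question about spines.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a finite oriented Poincar\'e complex of dimension $2m$. Its
{\it intersection form} is the pairing $(x,y)\mapsto\langle xy,[X]\rangle$ on
$H^m(X;\Z)$. The form is {\it odd} if some class has odd square, and
{\it even} otherwise.

Removing the top cell of $X$ leaves its {\it spine} $K$. Following Hodgson,
Klein and Richter~\cite{KR,KR2} asked when $\Sigma^jK$ is again a spine, and
they constructed periodic families of spines when the top cell splits off
stably. They also recorded two sources of counterexamples: Adams's theorem on
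the Hopf invariant~\cite{Adams-Hopf}, and an observation of Davis about odd
Euler characteristics. In both cases the complex that fails to exist would have
an odd form, and too much connectivity for its dimension. This leads to

{\flushleft\bf Question 1.} {\it For which $m$ and $k$ is there a $k$-connected
Poincar\'e complex of dimension $2m$ with odd intersection form?}
\smallskip

For $k=m-1$ this is the Hopf invariant one problem. Let $\phi(k)$ count the
integers $1\le s\le k$ congruent to $0,1,2$ or $4$ modulo $8$, and set
$a(k)=2^{\phi(k)}$:
$$
\begin{array}{c|cccccccc}
k & 1 & 2,3 & 4\text{--}7 & 8 & 9 & 10,11 & 12\text{--}15 & 16\\ \hline
a(k) & 2 & 4 & 8 & 16 & 32 & 64 & 128 & 256
\end{array}
$$
We have $a(k)>k$ and $\phi(k)\ge (k-1)/2$.

\begin{ex}
Cartesian powers of the complex, quaternionic and octonionic projective planes
have odd forms. They supply examples whenever $1\le k\le 7$ and $a(k)$
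divides $m$.
\end{ex}

There are no further projective planes, but the pattern continues.

\begin{bigthm}\label{main}
Let $k,m\ge1$. The following are equivalent.
\begin{enumerate}
\item Some $k$-connected Poincar\'e complex of dimension $2m$ has odd
intersection form.
\item Some $k$-connected closed smooth $2m$-manifold has odd intersection form.
\item $a(k)$ divides $m$.
\end{enumerate}
\end{bigthm}

The answer is therefore the same for PL and for topological manifolds. Note that
torsion in homology is allowed.

\begin{bigcor}\label{signature}
Let $m$ be even, let $1\le k<m$, and suppose $a(k)\nmid m$. The intersection
forms, modulo torsion, of the $k$-connected closed topological $2m$-manifolds
are precisely the even unimodular forms. The same holds for PL manifolds and for
Poincar\'e complexes.

In particular, if $k\ge 2\log_2n>0$, then a $k$-connected Poincar\'e complex of
dimension $n$ has even Euler characteristic and signature divisible by $8$.
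\end{bigcor}

Let us compare this with earlier work. Hoekzema~\cite{Hoekzema} deduced from the
Adem relations that if the Stiefel--Whitney classes $w_i$ of a Poincar\'e complex
vanish for $0<i<2^r$, then its Wu class $v_m$ vanishes unless $2^r$ divides $m$.
So (1) forces $m$ to be divisible by the least power of $2$ exceeding $k$. This
agrees with (3) for $k\le8$, but it grows only linearly with $k$. We know of no
better bound for Poincar\'e complexes or topological manifolds in general. For a
vector bundle over a $k$-connected space, Stong~\cite{Stong} showed that $w_i=0$
for $0<i<a(k)$. Thus (2)$\Rightarrow$(3) is known, and is due to Stong and
Hoekzema. Stong also showed that $w_{a(k)}$ can be nonzero. For
(3)$\Rightarrow$(2) we need it to be nonzero on an {\it integral} homology class.

The smooth argument proves that $v_m=0$, and for Poincar\'e complexes that
statement is false. The following is a consequence of Mahowald's construction of
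the $\eta_j$ family~\cite{Mahowald}.

\begin{bigprop}\label{modtwo}
For $m=2^j\ge16$ there is a $(7m/8)$-connected Poincar\'e complex $X$ of
dimension $2m$ and a class $x\in H^m(X;\F)$ with $x^2\ne0$.
\end{bigprop}

When $m$ is odd the form is skew symmetric. A {\it quadratic refinement} is then
a function $q\colon H^m(X;\Z)\to\Q/\Z$ such that
$$
q(x+y)=q(x)+q(y)+\tfrac12\langle xy,[X]\rangle .
$$
Kervaire and Milnor~\cite{KM} constructed one for $(m-1)$-connected manifolds when
$m\ne1,3,7$. The skew counterpart of Question 1 is

{\flushleft\bf Question 2.} {\it For which odd $m$ and which $k$ do the
$k$-connected Poincar\'e complexes of dimension $2m$ have natural quadratic
refinements?}

\begin{bigthm}\label{skew}
Let $m$ be odd and $1\le k<m$.
\begin{enumerate}
\item If $a(k)\nmid m+1$, then the $k$-connected Poincar\'e complexes $X$ of
dimension $2m$ have quadratic refinements $q_X$ such that $q_X\circ f^*=q_{X'}$
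for every degree one map $f\colon X\to X'$ between them.
\item If $a(k)\mid m+1$, then some $k$-connected closed smooth $2m$-manifold has no
quadratic refinement which is invariant under its orientation preserving
diffeomorphisms.
\end{enumerate}
\end{bigthm}

Both theorems rest on a vanishing result for Steenrod squares, Theorem~\ref{key}.
Here is its simplest form, which does not involve duality.

\begin{bigthm}\label{gap}
Let $Y$ be a CW complex of finite type with $H^i(Y;\F)=0$ for $n-k\le i<n$, where
$k\ge1$. Unless $a(k)$ divides $m$, the operation
$$
\Sq^m\colon H^{n-m}(Y;\Z)\to H^n(Y;\F)
$$
is zero.
\end{bigthm}

Adams's theorem assumes that all $m-1$ intermediate cohomology groups vanish.
Theorem~\ref{gap} says that the last $2\log_2m+2$ of them suffice. By
Theorem~\ref{main}, the divisibility condition is best possible.

Returning to spines, we obtain an explicit obstruction for all of Davis's
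examples and all of their suspensions.

\begin{bigcor}\label{spines}
Let $X$ be a connected Poincar\'e complex of dimension $2m\ge4$ with odd Euler
characteristic and $c$-connected spine $K$. If $j\ge1$ and $\Sigma^jK$ is the
spine of a Poincar\'e complex, then $a(c+j)$ divides $m+j$. In particular
$c+j<2\log_2(2m+2j)$.
\end{bigcor}

Our method combines Adams's integrality theorem for the Chern
character~\cite{Adams-Chern} with the operation $\psi^3$. The use of Adams
operations in such problems goes back to~\cite{Adams-VF,AA}, and their use in
connective $K$-theory to Mahowald and Milgram~\cite{MM}. In our situation the
classes in question need not lift to $K$-theory. We work instead with a Postnikov
section of $ko$, where the Chern character survives modulo a power of $2$.

In \S\ref{ko} we collect what we need about connective $K$-theory. In
\S\ref{squares} we prove Theorem~\ref{gap}. In \S\ref{odd} we construct manifolds
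with odd forms and prove Theorem~\ref{main} and Corollary~\ref{signature}.
Theorem~\ref{skew} is proved in \S\ref{quadratic}, and Proposition~\ref{modtwo}
and Corollary~\ref{spines} in \S\ref{last}.

\section{Wu classes and connective $K$-theory}\label{ko}

Poincar\'e complexes are finite and oriented. Unless we say otherwise, spectra are
localized at $2$ and their homology and cohomology have coefficients in
$\Z_{(2)}$. We write $\ord$ for the $2$-adic valuation and
$\beta\colon H_{i+1}(-;\F)\to H_i(-)$ for the Bockstein. Let $\A$ be the mod $2$
Steenrod algebra and $\chi$ its conjugation.

The Wu classes of a stable vector bundle $\xi$ with Thom class $U$ are defined by
$v_i(\xi)U=\chi(\Sq^i)U$. If $\nu$ is the normal bundle of a closed $n$-manifold
$N$, then
\begin{equation}\label{wu}
\langle\Sq^ix,[N]\rangle=\langle v_i(\nu),x\cap[N]\rangle
\qquad\text{for } x\in H^{n-i}(N;\F).
\end{equation}
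Hence $v_i(\nu)=0$ for $2i>n$. By passing to the double, one sees that this
vanishing also holds for compact manifolds with boundary.

Let $F_s$ be the $(s-1)$-connected cover of $ko$. There is a cofiber sequence
$$
F_s\longrightarrow ko\overset{p}\longrightarrow E_s
\overset{\partial}\longrightarrow\Sigma F_s
$$
in which $E_s$ has homotopy groups only in degrees less than $s$. We write $\iota$
for the generator of $H^0(-;\F)$ of $ko$ or of a Postnikov section. We will use
three known facts.

\begin{itemize}
\item[(a)] (Stong~\cite{Stong}.) If $\pi_sko\ne0$, then $H^*(F_s;\F)$ is generated
over $\A$ by its fundamental class. If $8\mid s$, the annihilator of this class is
$\A\Sq^1+\A\Sq^2$.
\item[(b)] (Adams~\cite{Adams-Chern}.) For $4\mid m$ there is a class
$c_m\in H^m(ko)$ with rational image $2^{m/2}\ch_{m/2}$ and mod $2$ reduction
$\chi(\Sq^m)\iota$. Here $\ch$ is the Chern character of the complexification,
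and $c_m$ is pulled back from Adams's class on $ku$.
\item[(c)] The Adams operation $\psi^3$ gives a self-equivalence $\psi$ of $ko$
which fixes the unit and acts on $\pi_{4i}ko$ as multiplication by $9^i$.
\end{itemize}

\begin{lem}\label{covers}
\begin{enumerate}
\item For $k\ge0$ the map $F_{k+1}\to ko$ is zero in mod $2$ homology, and it takes
$H_*(F_{k+1})$ into $2^{\phi(k)+1}H_*(ko)$.
\item If $4\nmid i$, then $H_i(F_s)$ is killed by $2$ for all $s\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\pi_sko\ne0$. By (a), the map $F_{s+1}\to F_s$ is zero in mod $2$
cohomology and homology. It therefore takes every integral homology class to a
multiple of $2$. Since $F_{k+1}\to ko$ is a composite of $\phi(k)+1$ such maps, (1)
follows.

For (2), we claim that the $\Sq^1$-homology of $H^*(F_s;\F)$ lies in degrees
divisible by $4$. For $s=0$ this is standard: the Bockstein acts on
$H_*(ko;\F)=\F[\zeta_1^4,\zeta_2^2,\zeta_3,\dots]$ by
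$\zeta_{i+1}\mapsto\zeta_i^2$, with homology $\F[\zeta_1^4]$. If
$\pi=\pi_sko\ne0$, we have a short exact sequence of $\A$-modules
$$
0\to H^{*-1}(F_{s+1};\F)\to H^*(\Sigma^sH\pi;\F)\to H^*(F_s;\F)\to0 .
$$
The middle term has no $\Sq^1$-homology above degree $s$. So the $\Sq^1$-homologies
of $F_s$ and $F_{s+1}$ agree above degree $s$, and the claim follows by induction.
The Bockstein spectral sequence of $F_s$ now collapses at its second page. Hence
all torsion in $H_*(F_s)$ has order $2$, and the free part lies in degrees
divisible by $4$.
\end{proof}

Set $\theta=\psi-1$. The next lemma is what makes our bound exact.

\begin{lem}\label{theta}
Let $k\ge4$ with $\pi_kko\ne0$. Put $s=k+1$ if $4\mid k$, and $s=k$ otherwise. There
is a map $\bar\theta\colon E_s\to E_{k+1}$ which is zero in mod $2$ homology and
satisfies $\bar\theta p\simeq p\theta$.
\end{lem}

\begin{proof}
We first cover $\theta$ by a map $\theta'\colon F_s\to F_{k+1}$ which is zero in
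mod $2$ cohomology. If $4\mid k$, take the self-map of $F_{k+1}$ induced by
$\theta$. It is zero in cohomology by (a), since $\psi$ fixes the mod $2$
fundamental class.

Otherwise $k=8t+1$ or $8t+2$ with $t\ge1$. Let $r=9^{2t}$, and write
$\theta=(r-1)+(\psi-r)$. Since $\pi_kko=\Z/2$, twice the identity of $F_k$ lifts to
a map $d\colon F_k\to F_{k+1}$. Then $\frac{r-1}2\,d$ covers $r-1$, and it is zero in
mod $2$ cohomology because $\frac{r-1}2$ is even. The self-map $\psi-r$ of $F_{8t}$
is zero on $\pi_{8t}$, so it lifts to $F_{8t+1}$. It lifts further to $F_{k+1}$,
because by (a) the mod $2$ cohomology of $F_{8t}$ vanishes in degrees $8t+1$ and
$8t+2$. The composite $F_k\to F_{8t}\to F_{k+1}$ covers $\psi-r$, and its first map
is zero in mod $2$ cohomology. Let $\theta'$ be the sum of the two covering maps.

In either case, complete $\theta'$ and $\theta$ to a map of cofiber sequences
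$$
\begin{CD}
F_s @>>> ko @>p>> E_s @>\partial>> \Sigma F_s\\
@V\theta'VV @V\theta VV @V\bar\theta VV @VV\Sigma\theta'V\\
F_{k+1} @>>> ko @>p>> E_{k+1} @>\partial>> \Sigma F_{k+1}.
\end{CD}
$$
Since $H^*(ko;\F)$ is cyclic, $H^*(E_{k+1};\F)$ is generated over $\A$ by $\iota$ and
the image of $\partial^*$. The map $\bar\theta^*$ kills $\iota$ because $\theta$ is
zero on $\pi_0$. It kills the image of $\partial^*$ by the choice of $\theta'$.
\end{proof}

\section{Steenrod squares across a gap}\label{squares}

Fix $k\ge1$, and let $R$ be the Postnikov section of the sphere spectrum which
retains the homotopy groups in degrees less than $k$. The cofiber $R/S^0$ is
$k$-connected. We evaluate mod $2$ cohomology classes on $R$-homology classes by
means of the map $\iota\colon R\to H\F$.

\begin{thm}\label{key}
Suppose $a(k)\nmid m$. For every spectrum $Y$, every $x\in H^{n-m}(Y)$ and every
$y\in R_n(Y)$, we have $\langle\Sq^mx,y\rangle=0$.
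\end{thm}

\begin{proof}
Regard $x$ as a map $Y\to\Sigma^{n-m}H\Z$, so that $x_*y\in\pi_m(R\wedge H\Z)$.
Switching the factors gives a class $z\in H_m(R)$. The switch on $H\F\wedge H\F$
induces the conjugation of the dual Steenrod algebra, so
$$
\langle\Sq^mx,y\rangle=\langle\chi(\Sq^m)\iota,z\rangle .
$$
We will show that $\chi(\Sq^m)\iota$ vanishes on every class $z\in H_m(R)$.

Note that $H^i(R;\F)=0$ for $1\le i\le k$. If $m$ is odd, then
$\chi(\Sq^m)\in\A\Sq^1$ and we are done. If $m\equiv2\pmod4$, then $k\ge2$. The Adem
relation $\Sq^{4l+2}=\Sq^2\Sq^{4l}+\Sq^1\Sq^{4l}\Sq^1$ shows that
$\chi(\Sq^m)\in\A\Sq^1+\A\Sq^2$, and we are done again. So assume $4\mid m$, which
forces $k\ge4$. Passing to a lower Postnikov section without changing $\phi(k)$, we
may assume $\pi_kko\ne0$. Let $s$ and $\bar\theta$ be as in Lemma~\ref{theta}.

The unit $S^0\to E_s$ extends to a map $u\colon R\to E_s$. Indeed, the obstruction is
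the composite $\Sigma^{-1}(R/S^0)\to S^0\to E_s$, whose source is
$(k-1)$-connected. If $s=k$, it is null. If $s=k+1$, it is determined by its effect
on $\pi_k$, and this is zero because $\pi_kS^0$ is finite and $\pi_kko$ is torsion
free. The composite $\bar\theta u$ is null on $S^0$, so it factors through the
$k$-connected spectrum $R/S^0$. As $E_{k+1}$ has no homotopy above degree $k$, we
conclude that
\begin{equation}\label{invariant}
\bar\theta u\simeq *.
\end{equation}

Next we decompose $u_*z\in H_m(E_s)$. By Lemma~\ref{covers}(2), the class
$\partial_*u_*z\in H_m(\Sigma F_s)=H_{m-1}(F_s)$ is killed by $2$. So it is the
Bockstein of a mod $2$ class. By Lemma~\ref{covers}(1), $\partial_*$ is onto in
mod $2$ homology. Hence
$$
u_*z=p_*z_0+\beta z_1,\qquad z_0\in H_m(ko),\quad z_1\in H_{m+1}(E_s;\F).
$$
It suffices to show that $\chi(\Sq^m)\iota$ vanishes on each summand.

On the second summand its value is $\langle\Sq^1\chi(\Sq^m)\iota,z_1\rangle$. By (b),
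the operation $\Sq^1\chi(\Sq^m)$ kills the generator of $H^*(ko;\F)$, so by (a) it
lies in $\A\Sq^1+\A\Sq^2$. It therefore kills $\iota\in H^0(E_s;\F)$ too, since $E_s$
has no mod $2$ cohomology in degrees $1$ and $2$.

For the first summand, \eqref{invariant} and Lemma~\ref{theta} give
$$
0=\bar\theta_*u_*z=p_*\theta_*z_0+\beta\bar\theta_*z_1=p_*\theta_*z_0
\in H_m(E_{k+1}).
$$
Thus $\theta_*z_0$ comes from $H_m(F_{k+1})$, and is divisible by $2^{\phi(k)+1}$ by
Lemma~\ref{covers}(1). By (c), $\theta$ acts on $H_m(ko;\Q)$ as multiplication by
$3^{m/2}-1$. Evaluating $c_m$, we get
$$
(3^{m/2}-1)\,\langle c_m,z_0\rangle\equiv0\pmod{2^{\phi(k)+1}} .
$$
Since $4\mid m$ and $a(k)\nmid m$, we have $\ord(3^{m/2}-1)=\ord(m)+1\le\phi(k)$. So
$\langle c_m,z_0\rangle$ is even. By (b), $\chi(\Sq^m)\iota$ vanishes on $p_*z_0$.
\end{proof}

\begin{lem}\label{lift}
Let $Y$ be a CW complex of finite type with $H_i(Y;\F)=0$ for $n-k\le i<n$. Then
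$R_n(Y)\to H_n(Y;\Z_{(2)})$ is an isomorphism, and $R_n(Y)\to H_n(Y;\F)$ is onto.
\end{lem}

\begin{proof}
For $0<j<k$ the group $\pi_jR$ is a finite $2$-group, so $H_{n-j}(Y;\pi_jR)$ and
$H_{n-j-1}(Y;\pi_jR)$ vanish. The first statement follows from the
Atiyah--Hirzebruch spectral sequence. The second then holds because
$H_{n-1}(Y;\Z_{(2)})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $x\in H^{n-m}(Y;\Z)$. By Lemma~\ref{lift} and Theorem~\ref{key}, $\Sq^mx$
vanishes on all of $H_n(Y;\F)$.
\end{proof}

\begin{rem}
Suppose only that the Spivak fibration of a Poincar\'e complex $X^{2m}$ is trivial
over the $k$-skeleton. A trivialization maps the $k$-skeleton of the Thom spectrum
to $S^0$, and this extends to a Thom class in $R$-cohomology. Capping with the
normal invariant lifts $[X]$ to $R_{2m}(X)$. So Theorem~\ref{key} shows that the
form of $X$ is even unless $a(k)\mid m$, with no hypothesis on connectivity or on
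the fundamental group.
\end{rem}

\section{Manifolds with odd intersection form}\label{odd}

Let $B_k$ be the $k$-connected cover of $BO$, and let $v_m\in H^m(B_k;\F)$ be the Wu
class of the universal bundle.

\begin{prop}\label{bundle}
Let $k\ge1$ and $m=a(k)$. There is a class $z\in H_m(B_k;\Z)$ such that
$\langle v_m,z\rangle\ne0$.
\end{prop}

\begin{proof}
We are free to increase $k$ as long as $\phi(k)$ is unchanged. So we may assume that
$k\equiv0,1,3$ or $7\pmod8$. We need a stable bundle $\xi$ which is trivial over the
$k$-skeleton of its base, and an integral class on which $v_m(\xi)$ is nonzero.

\smallskip
{\it The cases $k\not\equiv0\pmod 8$.} Let $H$ be the Hopf bundle over $\CP^N$, with
$N$ large, and let $y\in\widetilde{KO}(\CP^N)$ be the realification of $H-1$. Say
that a class has {\it filtration} $s$ if it is trivial over the $(s-1)$-skeleton.
Filtrations add under products. The class $y$ has filtration $2$. The class $2y$ has
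filtration $4$, since $\widetilde{KO}(S^2)=\Z/2$. The class $y^2$ has filtration $8$,
since $\widetilde{KO}(\CP^2)=\Z$ is detected by the Chern character and
$\widetilde{KO}(S^6)=0$. Hence
$$
\xi=\begin{cases}
y^{2t} & \text{if } k=8t-1,\\
y^{2t+1} & \text{if } k=8t+1,\\
2y^{2t+1} & \text{if } k=8t+3
\end{cases}
$$
has filtration $k+1$. In these three cases $m$ is $2^{4t-1}$, $2^{4t+1}$ and
$2^{4t+2}$ respectively.

On $\RP^{2N}$ the class $y$ pulls back to $2\ell$, where $\ell$ is the reduced
canonical line bundle. Since $\ell^2=-2\ell$, the class $\xi$ pulls back to
$\pm m\ell$. Pullback is injective in mod $2$ cohomology, so $w_i(\xi)=0$ for $0<i<m$
and $w_m(\xi)\ne0$. It follows that $v_m(\xi)=w_m(\xi)$, and this is nonzero on
$[\CP^{m/2}]$.

\smallskip
{\it The case $k=8t$.} Here $t\ge1$ and $m=2^{4t}$. For a map $f\colon Y\to ko$ and a
class $e\in H_d(Y)$ with $4\mid d$, put
$$
c(f,e)=\langle c_d,f_*e\rangle=2^{d/2}\langle\ch f,e\rangle .
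$$
This number is multiplicative for external products. We will build $\xi$ from two
factors. Let
$$
P=\CP^4\wedge\CP^8\wedge\dots\wedge\CP^{m/4},\qquad Y=\CP^1\wedge\CP^1\wedge P,
$$
where the exponents in $P$ run through powers of $2$. Then $Y$ has dimension $m-4$
and is a smash product of $4t-1$ projective spaces $\CP^{n_i}$. Let $f\colon Y\to ko$
be the realification of the external product of the classes $H-1$. The space $Y$ is
$(8t-3)$-connected and $\pi_{8t-2}ko=\pi_{8t-1}ko=0$, so $f$ lifts to $F_{8t}$. Each
$n_i$ is a power of $2$, so $\ord(n_i!)=n_i-1$. Therefore
$$
c(f,[Y])=2\prod_i\frac{2^{n_i}}{n_i!}\qquad\text{has valuation }4t .
$$

For the second factor, note that $\chi(\Sq^4)\iota\ne0$ in $H^4(ko;\F)$, and that
$H_3(ko;\F)=0$. So $c_4$ is odd on some class $e_0\in H_4(ko)$. The group $H_4(H\Z)$ is
killed by $2$, so $2e_0$ lifts to $H_4(F_1)$. Let $M$ be a finite $4$-skeleton of the
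unlocalized spectrum $F_1$, with cells in dimensions $1$ through $4$. We obtain a map
$g\colon M\to F_1$ and a class $e\in H_4(M;\Z)$ with $\ord c(g,e)=1$.

The cells of $\Sigma^3M$ lie in dimensions $4$ through $7$. By the Freudenthal
theorem it is the suspension spectrum of a finite complex $L$. So $Y\wedge M$ is the
suspension spectrum of $Z=\Sigma L\wedge P$. The product of $f$ and $g$ factors
through $F_{8t}\wedge F_1$, and hence lifts to $F_{8t+1}$. An odd multiple of it is
given by a map $\xi\colon Z\to B_k$. With $z=[Y]\times e\in H_m(Z;\Z)$ we have
\begin{equation}\label{value}
\ord c(\xi,z)=4t+1 .
\end{equation}

The bundle $\xi$ is spin. Its Thom class in $ko$-theory~\cite{ABS} has Chern
character $\hat A(\xi)^{-1}U$. Pulling back $c_m$ along this Thom class and using (b),
we find that
$$
\langle v_m(\xi),z\rangle\equiv2^{m/2}\langle\hat A(\xi)^{-1},z\rangle\pmod2 .
$$
In terms of the Bernoulli numbers $b_2=\frac16$, $b_4=-\frac1{30},\dots$ one has
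$$
\log\frac{\sinh(x/2)}{x/2}=\sum_{i\ge1}\frac{b_{2i}}{2i}\,\frac{x^{2i}}{(2i)!},
\qquad\text{whence}\qquad
\log\hat A(\xi)^{-1}=\sum_{i\ge1}\frac{b_{2i}}{4i}\,\ch_{2i}\xi .
$$
Cup products vanish in the suspension $Z$, so
$$
2^{m/2}\langle\hat A(\xi)^{-1},z\rangle=\frac{b_{m/2}}m\,c(\xi,z).
$$
Von Staudt's theorem gives $\ord b_{m/2}=-1$, and $\ord m=4t$. By~\eqref{value}, the
right side is a $2$-adic unit.
\end{proof}

We recall surgery below the middle dimension (\cite[Ch.~1]{Wall}, \cite{Kreck}). For
$m\ge2$, it converts $S^{2m}$ into a closed smooth $2m$-manifold $N$ whose normal
bundle is classified by an $m$-connected map
\begin{equation}\label{surgery}
\nu\colon N\to B_k .
\end{equation}
If $k<m$, then $N$ is $k$-connected.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (2) implies (1). Let $X$ be as in (1). By duality, $H^i(X;\F)=0$ for
$2m-k\le i<2m$. An integral class $x$ of odd square has $\Sq^mx\ne0$, so
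Theorem~\ref{gap} gives (3).

Now assume (3). Products of manifolds with odd forms have odd forms, so we may take
$m=a(k)$. Then $k<m$. Let $N$ be as in~\eqref{surgery}. The map $\nu$ is onto in
$H_m(-;\Z)$, so the class $z$ of Proposition~\ref{bundle} equals $\nu_*(x\cap[N])$ for
some $x\in H^m(N;\Z)$. By~\eqref{wu}, the square of $x$ is odd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{signature}]
The forms are even by Theorem~\ref{main}. The hypotheses imply $m\ge4$. So every even
unimodular form is realized by an $(m-1)$-connected closed PL manifold, obtained by
plumbing and coning off the boundary~\cite[Ch.~V]{Browder-book}.

In the last statement we may assume $n=2m$. If $k\ge2\log_2n$, then
$a(k)\ge n/\sqrt2>m$, so the form is even by Theorem~\ref{main}. An even unimodular
form has even rank, and in the symmetric case its signature is divisible by $8$.
Finally, the Euler characteristic has the same parity as the rank.
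\end{proof}

\section{Quadratic refinements}\label{quadratic}

In this section $m$ is odd and $1\le k<m$, so $m\ge3$. We follow the construction of
Browder~\cite{Browder} and Brown~\cite{Brown}. Their hypothesis is the vanishing of
a universal Wu class, and Theorem~\ref{key} will take its place.

Let $K=K(\Z,m)$. Stably, the addition map $K\times K\to K$ is the sum of the two
projections and a map which factors through the Hopf construction
$h\colon\Sigma^\infty K\wedge K\to\Sigma^\infty K$. Let $\lambda\in\pi^s_{2m}(K)$ be
the restriction of $h$ to the bottom cell.

\begin{lem}\label{lambda}
If $a(k)\nmid m+1$, then the image of $\lambda$ in $R_{2m}(K)$ has order exactly $2$.
\end{lem}

\begin{proof}
Addition is commutative, and the switch map has degree $-1$ on the bottom cell of
$K\wedge K$. So $2\lambda=0$.

Let $\Phi$ be the fiber of the fundamental class
$\epsilon\colon\Sigma^\infty K\to\Sigma^mH\Z$. By Serre's computation of
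$H^*(K;\F)$, the map $\epsilon^*$ is bijective in mod $2$ cohomology through degree
$2m$. In degree $2m+1$ it is onto, with kernel spanned by $\Sq^{m+1}$ of the
fundamental class. Hence $\Phi$ is $(2m-1)$-connected, and
$\pi_{2m}\Phi=\pi^s_{2m}(K)$ is cyclic, with its generator detected by the functional
operation $\Sq^{m+1}$. This operation detects $\lambda$, since the Hopf construction
has Hopf invariant one (cf.~\cite{Brown}). So $R_{2m}(\Phi)=\pi_{2m}\Phi$ is $\Z/2$,
generated by $\lambda$. In the exact sequence
$$
R_{2m+1}(\Sigma^mH\Z)\to R_{2m}(\Phi)\to R_{2m}(K)
$$
the first map evaluates $\Sq^{m+1}$ of the fundamental class. It is zero by
Theorem~\ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{skew}]
(1). By Lemma~\ref{lambda}, we can fix a homomorphism $\rho\colon R_{2m}(K)\to\Q/\Z$
with $\rho(\lambda)=\frac12$. By duality and Lemma~\ref{lift}, the fundamental class
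of $X$ has a unique lift $[X]_R\in R_{2m}(X)$. Uniqueness implies that degree one maps
preserve these lifts. For $x\colon X\to K$, define
$$
q_X(x)=\rho(x_*[X]_R).
$$
This is natural. The stable decomposition of the addition map gives
$$
(x+y)_*[X]_R=x_*[X]_R+y_*[X]_R+\langle xy,[X]\rangle\,\lambda ,
$$
so $q_X$ is a quadratic refinement.

\smallskip
(2). By Theorem~\ref{main}, there is a $k$-connected closed smooth $(2m+2)$-manifold
with odd form. By~\eqref{wu}, it provides a class $z\in H_{m+1}(B_k;\Z)$ with
$\langle v_{m+1},z\rangle\ne0$. Let $N^{2m}$ be as in~\eqref{surgery}. By the relative
Hurewicz theorem, the image of $z$ in $H_{m+1}(B_k,N;\Z)$ is represented by a map
$(D^{m+1},S^m)\to(B_k,N)$. Since $N$ is simply connected and $m\ge3$, we may assume
that its boundary is an embedded sphere $S\subset N$. This sphere is null homologous,
because $z$ is an absolute class.

The disk gives a stable trivialization of the normal bundle of $S$, and hence an
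element $o\in\pi_m(O/O(m))\cong\Z/2$. Suppose $o=0$. Then we can do surgery on $S$, and
$\nu$ extends over the trace $T$ of the surgery so that the core of the handle is
mapped by our disk~\cite[Ch.~1]{Wall}. The class $z$ then dies in
$H_{m+1}(B_k,T;\Z)$, so it lifts to $H_{m+1}(T;\Z)$. This is impossible, since
$v_{m+1}$ vanishes on the normal bundle of the $(2m+1)$-manifold $T$. Hence $o\ne0$.
The generator of $\pi_m(O/O(m))$ maps to the tangent bundle $TS^m$ in
$\pi_{m-1}O(m)$, so this is the normal bundle of $S$.

Let $X=N\,\#\,(S^m\times S^m)\,\#\,(S^m\times S^m)$. Identify $H^m(X;\Z)$ with
$H_m(X;\Z)$, and let $e_1,e_2$ be the classes of $S^m\times *$ in the last two
summands. Each $e\in\{e_1,e_2,e_1+e_2\}$ is represented by an embedded sphere which
has trivial normal bundle and misses $S$. Joining it to $S$ by a tube, we represent $e$
by a sphere with normal bundle $TS^m$. The Dehn twist about this sphere is an
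orientation preserving diffeomorphism, which acts on homology by
$x\mapsto x\pm(x\cdot e)e$.

Suppose $q$ is an invariant refinement. Choose $x$ with $x\cdot e=1$. Then
$q(x\pm e)=q(x)$, so $q(\pm e)=\frac12$. Since $q(-e)=-q(e)$, we get $q(e)=\frac12$ for
all three classes $e$. This contradicts the equation $q(e_1+e_2)=q(e_1)+q(e_2)$.
\end{proof}

\section{Proof of Proposition \ref{modtwo} and Corollary \ref{spines}}\label{last}

In this section spectra are not localized.

\begin{proof}[Proof of Proposition \ref{modtwo}]
Mahowald~\cite{Mahowald} constructs a finite spectrum $C$ with cells in dimensions
$7m/8$ through $m-1$, and a map $f\colon C\to S^0$ such that $\Sq^m$ is nonzero on the
bottom class of the mapping cone. The operations $\Sq^{2^i}$ with $2^i<m$ vanish on
this class for dimensional reasons. They generate $\A$ below degree $m$, so
$\chi(\Sq^m)$ is nonzero on the bottom class as well.

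Let $A=\Sigma C$, and let $A^*$ be its Spanier--Whitehead $2m$-dual. The cells of $A^*$
lie in dimensions $m$ through $9m/8-1$. By the Freudenthal theorem, we may take $A$ and
$A^*$ to be suspensions of finite complexes $A_0$ and $A_1$. The same theorem represents
the duality map and the dual of $f$ by maps of spaces
$$
D\colon S^{2m-1}\to\Sigma A_0\wedge A_1,\qquad\alpha\colon S^{2m-1}\to A^* .
$$
By duality, $\Sq^m\colon H^m\to H^{2m}$ is nonzero in the mod $2$ cohomology of the
mapping cone of $\alpha$. Let $i$ and $i'$ be the inclusions of $A$ and $A^*$ in their
wedge, and let $X$ be the mapping cone of
$$
[i,i']\circ D+i'\circ\alpha\colon S^{2m-1}\to A\vee A^* ,
$$
where $[i,i']$ is the Whitehead product (compare~\cite[\S\S2--3]{KR}). Then $X$ is
$(7m/8)$-connected.

Over any field, the cup product into $H^{2m}(X)$ vanishes on
$\tilde H^*(A)\otimes\tilde H^*(A)$. On $\tilde H^*(A)\otimes\tilde H^*(A^*)$ it is, up
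to sign, the perfect pairing given by $D$. Its matrix is therefore block triangular and
nonsingular, so $X$ is a Poincar\'e complex. Collapsing $A$ maps $X$ to the mapping cone
of $\alpha$ with degree one on the top cell. This gives a mod $2$ class with nonzero
square.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spines}]
Let $Y$ be a Poincar\'e complex with spine $\Sigma^jK$. The reduced mod $2$ homology of
$K$ has odd total dimension, and it is symmetric about degree $m$. That of $\Sigma^jK$
is symmetric about half the dimension of $Y$. Hence $Y$ has dimension $2m+2j$ and odd
Euler characteristic. Its intersection form thus has odd rank, and so is odd. Since $Y$
is $(c+j)$-connected, Theorem~\ref{main} shows that $a(c+j)$ divides $m+j$. The
inequality follows from Corollary~\ref{signature}.
\end{proof}

For example, $\CP^2$ has spine $S^2$, and $a(j+1)$ divides $j+2$ only for $j=2$ and
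$j=6$ when $j\ge1$. These values are realized by the quaternionic and octonionic planes.

Theorem~\ref{main} does not say which odd forms occur. The manifolds of \S\ref{odd} are
boundaries, so they have signature zero. Connected sum with plumbings produces
topological manifolds with odd form and any signature divisible by $8$. We end with a
question: when $a(k)$ divides $m$, which residues modulo $8$ are signatures of
$k$-connected Poincar\'e complexes of dimension $2m$?

\end{document}
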